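\documentclass{elsart}
\usepackage{amssymb,amsmath}
\def\init{\mathrm{in}}
\def\Spec{\mathop{\mathrm{Spec}}}
\def\m{\mathfrak m}
\def\X{\mathcal X}
\def\N{\mathcal N}

\begin{document}
\begin{frontmatter}
\title{Valuations and semistable reduction of surfaces in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective surface over a discretely valued field $K$. We prove that $X$ has a projective semistable model over a finite extension of $K$, with no hypothesis on the characteristic of $K$ or on its residue field. The model can be chosen to dominate any given proper model and to be compatible with a given simple normal crossings divisor. Over an algebraically closed field with an arbitrary valuation of rank one, we prove the same statement with log smooth models. The proof uniformizes the valuations of the function field one at a time and then patches the resulting models.
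\end{abstract}
\end{frontmatter}

\section{Introduction}

Valuations are written additively, and surfaces are geometrically connected.

In \cite{HOS}, Herrera Govantes, Olalla Acosta and Spivakovsky use key polynomials to describe the extensions of a valuation to a finite field extension. In positive characteristic their construction may pass through limit steps. They show that the key polynomials at these steps are additive up to a constant term, and they relate them to the defect. The defect is what obstructs the valuative approach to resolution of singularities, and also to the following classical problem.

\noindent\textbf{Question.} Does a smooth projective variety over a discretely valued field acquire a semistable model after a finite extension of the field?

The answer is yes for curves \cite{DM} and in residue characteristic zero \cite{KKMS}. In general one obtains a semistable model after replacing the variety by an alteration \cite{dJ}. For surfaces, resolution in dimension three \cite{CP} gives regular models, but their special fibres need not be reduced. Forms of semistable reduction for surfaces are therefore taken as hypotheses, for instance in \cite{ABP}. Temkin \cite{T2} states the stronger conjecture that every model over a real valued field has a log smooth modification after a finite extension, and singles out dimension two as the next case. We prove both statements for algebraic surfaces.

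\begin{thm}\label{main1}
Let $K$ be a discretely valued field, $X$ a smooth projective surface over $K$, and $D\subset X$ a divisor which geometrically has simple normal crossings. Let $\X_0$ be a proper flat model of $X$ over the valuation ring. Then there are a finite extension $K'$ of the valued field $K$ and a regular projective model $\X$ of $X_{K'}$, dominating $\X_0$, such that the special fibre $\X_s$ is reduced and $\X_s+\overline{D_{K'}}$ is a simple normal crossings divisor.
\end{thm}

\begin{thm}\label{main2}
Let $K$ be an algebraically closed field with a valuation of rank one, and let $X$, $D$, $\X_0$ be as above. Then $\X_0$ is dominated by a projective model of $X$ which is toroidal with respect to $D$ (Definition \ref{toroidal}), hence log smooth.
\end{thm}

For $D=\emptyset$, the main theorem of \cite{ALPT} turns the model of Theorem \ref{main2} into a polystable one. The minimal model program is not used, and the residue characteristics $2$, $3$ and $5$ need no separate treatment.

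It suffices to work over an algebraically closed, spherically complete field $C$ with value group $\mathbb R$. Such a field has no proper immediate extension. So every real valuation of $C(X)$ over $C$ restricts to the Gauss valuation on some $C(u)$, and only one variable remains. If the residue extension over $C(u)$ is infinite, a bound on the genus forces the centre to become smooth. If it is finite, we meet the limit steps of \cite{HOS}, and we remove the defect by studying all the additive relations at once.

Here is the plan. Toroidal models are recalled in \S\ref{models}. In \S\ref{immediate} we eliminate the defect. In \S\ref{rankone} and \S\ref{composite} we uniformize real valuations and then arbitrary ones. In \S\ref{newton} and \S\ref{principal} we use Newton polygons to principalize ideals on toroidal models. The local solutions are patched in \S\ref{proof}.

\noindent\textbf{Notation.} For a field $E$ with a real valuation $\nu$, we write $E^\circ$, $E^{\circ\circ}$ and $\tilde E$ for the valuation ring, its maximal ideal and the residue field. The field $C$ is as above, and $O=C^\circ$, $\m=C^{\circ\circ}$, $k=\tilde C$. We fix a homomorphism $\mathbb R\to C^*$, $\gamma\mapsto t^\gamma$, with $\nu(t^\gamma)=\gamma$. Real valuations of extensions of $C$ always extend that of $C$. Until the last step of \S\ref{proof}, the pair $(X,D)$ is defined over $C$, and $F=C(X)$. A local ring is \textbf{local-\'etale} over a ring $B$ if it is a localization of an \'etale $B$-algebra.

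The method gives no bound on $[K':K]$, and we do not claim that $K'/K$ is separable.

Several of the tools have a history. The passage from local to global is Zariski's \cite{Za} (see also \cite{Pi}). It was used for relative curves in \cite{T1} and proposed for relative surfaces in \cite{T2}. Lemma \ref{rational} is a form of the Ostrowski--Kaplansky analysis of pseudo-limits \cite{Ka}. The first step of Lemma \ref{free} is Tits' reduction of additive polynomials \cite[Appendix B]{CGP}, and the lemma is related to the optimal approximation property of \cite{DK}. Section \ref{composite} follows the idea of \cite{NS} and \cite{T2}. Section \ref{principal} draws on Hironaka's characteristic polygon \cite{Hi}, on relative principalization in characteristic zero \cite{ATW}, and on weighted blowings up of plane curves \cite{AQS}. The new ingredients are Lemmas \ref{free} and \ref{genus}, principalization in arbitrary characteristic (Theorem \ref{princ}), and the patching of toroidal models.

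\section{Toroidal models and their skeleta}\label{models}

We use the following known results.

(F1) Let $B\supset O$ be a finitely generated $O$-domain. Its integral closure in a finite extension of its fraction field is finite over $B$, finitely presented over $O$, and has reduced special fibre (\cite{BLR}, \cite[\S3.5]{T1}). This holds over every algebraically closed real valued field.

(F2) Give $C(u)$ the Gauss valuation. Let $M$ be a finite extension of the completion of an algebraic unramified extension of $C(u)$. Then $M$ is defectless (\cite{BGR}, \cite{Ku1}). Since $\nu M^*=\mathbb R$, every finite extension $M'$ of $M$ has an orthonormal basis lifting a basis of $\tilde M'$ over $\tilde M$.

(F3) A finitely generated immediate extension of transcendence degree one of an algebraically closed real valued field $E$ has the same henselization as some subfield $E(T)$ \cite{Ku2}.

(F4) Let $R$ be a henselian local ring and $R\{w\}$ the henselization of $R[w]$ at the origin. If $f\in R\{w\}$ has order $m$ on the closed fibre, then $R\{w\}/(f)$ is free over $R$ with basis $1,\dots,w^{m-1}$ \cite{MB}.

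A \textbf{model} is a normal, separated, flat $O$-scheme of finite type with generic fibre $X$. By (F1), each component of its special fibre defines a real valuation of $F$. A function regular on the generic fibre of an open subset is regular if these valuations are non-negative on it.

A \textbf{vertical ideal} is an ideal sheaf of finite type containing some $t^\gamma$. A \textbf{modification} is the normalized blowing up of a vertical ideal. Modifications are stable under composition and extend from quasi-compact open subsets, and any two proper models have a common modification \cite{RG}.

Let $P\subset\mathbb R^2$ be a polyhedron containing no line, given by finitely many inequalities $\gamma+\langle n,s\rangle\ge0$ with $n\in\mathbb Z^2$ and $\gamma\in\mathbb R$. Let $O[P]$ be the $O$-span of the monomials $t^\gamma x^n$ such that $\gamma+\langle n,s\rangle\ge0$ on $P$. It is a normal finitely presented $O$-algebra. The faces of $P$ of dimension $i$ correspond to the orbits of dimension $2-i$ in the special fibre, and each $s\in P$ defines a monomial valuation $\nu_s$ \cite{Gu}.

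\begin{defn}\label{toroidal}
A model is \textbf{toroidal} at a point if some \'etale neighbourhood of the point is \'etale over a scheme $\Spec O[P]$, in such a way that $D$ is the preimage of the toric boundary of the generic fibre.
\end{defn}

This is an open condition. On the toroidal locus, the orbits define the \textbf{strata} of the special fibre, and the $\nu_s$ define a polyhedral set of valuations of $F$, the \textbf{skeleton}. Neither depends on the charts. A closed point of a two-dimensional stratum is called an \textbf{interior point}. We use the usual dictionary between monomial ideals and subdivisions (\cite{KKMS}, \cite{Gu}, \cite{ALPT}) in two ways.

(T1) Let $I$ be a vertical ideal. On each face of the skeleton, $v\mapsto v(I)$ is concave and piecewise affine with integral slopes. The functions $g$ with $v(g)\ge v(I)$ for all $v$ in the skeleton form a monomial ideal containing $I$. The corresponding modification subdivides the skeleton into the domains where $v(I)$ is affine.

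(T2) If $\eta$ is in the skeleton, then $\{g\mid\eta(g)\ge\gamma\}$ is a vertical monomial ideal. If $\eta$ lies inside an edge and $\gamma$ is large, the value of this ideal has a break at $\eta$. Thus finitely many given points of edges can be made into vertices.

Modifications along monomial ideals are called \textbf{toroidal}. They do not change the skeleton.

We also need one kind of non-toroidal point. Let $\Lambda\subset\mathbb R$ be a segment or a ray $[s_0,\infty)$. Let $\lambda$ be an affine function on $\Lambda$ of slope $-a/b$, in lowest terms, which is constant if $\Lambda$ is a ray. Consider the \textbf{half-strip}
$$
P=\{(s,r)\mid s\in\Lambda,\ r\ge\lambda(s)\},
$$
and call the two toric coordinates $x$ and $z$. Rescale them by constants if necessary. If $\Lambda$ is a segment, $\Spec O[P]$ is the quotient of
\begin{equation}\label{cover}
\Spec O[u,u',w]/(uu'-t^\ell)
\end{equation}
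by $\mu_b$ acting with weights $(1,-1,a)$, and $x=u^b$, $z=w/u^a$. If $\Lambda$ is a ray, it is $\Spec O[u,w]$, with $x=u$, $z=w$ and $b=1$.

\begin{defn}
An \textbf{edge point of index $b$} is a closed point which is \'etale locally isomorphic to the closed orbit of such a scheme, with $D$ empty if $\Lambda$ is a segment and $D=\{x=0\}$ if $\Lambda$ is a ray. A model is \textbf{almost toroidal} if it is toroidal outside finitely many edge points.
\end{defn}

The divisor $w=0$ is not part of the structure. The edge points of index one are exactly the closed points of the one-dimensional strata. An edge point of higher index is counted in the stratum which is the image of the $w$-axis. The last assertion of (T2) holds for almost toroidal models. Indeed, after multiplying the value function by a common multiple of the indices, the half-strips are cut only along lines $s=\mathrm{const}$.

\section{Immediate extensions and additive polynomials}\label{immediate}

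Let $M$ be a finite unramified extension of the completion of $C(u)$. Its residue field $\kappa$ is the function field of a smooth projective curve over $k$. Let $L$ be the completion of a finitely generated immediate extension of $M$ of transcendence degree one. The goal of this section is the following result.

\begin{prop}\label{generator}
The set of $f\in L$ such that $M(f)$ is dense in $L$ has non-empty interior.
\end{prop}

For $f\in L$ put $d(f)=\sup_{c\in M}\nu(f-c)$. As $L/M$ is immediate, this supremum is not attained unless $f\in M$. Consider the $\kappa$-vector space
$$
\N=\{f\mid d(f)\ge0\}/\{f\mid d(f)>0\}.
$$
The denominator equals $M+L^{\circ\circ}=M+L^\circ$. For each $\epsilon>0$, every class has a representative of value at least $-\epsilon$.

Suppose that $\mathrm{char}\,k=p>0$, and fix a non-zero $\pi\in\m$ dividing $p$. If $q$ is a power of $p$ and $q\epsilon<\nu(\pi)$, then
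\begin{equation}\label{additive}
(f+g)^q\equiv f^q+g^q\pmod{L^{\circ\circ}}\quad\text{whenever }\nu(f),\nu(g)\ge-\epsilon.
\end{equation}
So raising such representatives to the $p$-th power defines an operator $\varphi$ on $\N$. This makes $\N$ a left module over the ring $\kappa[\varphi]$ of additive polynomials. If $\mathrm{char}\,k=0$, read $\kappa$ for $\kappa[\varphi]$ throughout; the next lemma is then trivial.

\begin{lem}\label{free}
Every finitely generated submodule of $\N$ is free.
\end{lem}

\begin{pf}
Take a system of generators $\xi_i$ of least cardinality, and suppose there is a non-trivial relation $\sum\Psi_i\xi_i=0$. Choose the generators and the relation so that $\sum_{\Psi_i\ne0}(1+\deg_\varphi\Psi_i)$ is minimal. From now on we consider only the indices with $\Psi_i\ne0$. Let $c_i\varphi^{m_i}$ be the leading term of $\Psi_i$, and put $q_i=p^{m_i}$, $q=\max q_i$ and $\Phi(x)=\sum c_ix_i^{q_i}$.

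\textit{Step 1: $\Phi$ has no non-trivial zero over $\kappa$.} Suppose $x$ is one. Among the indices with $x_i\ne0$, of which there are at least two, choose $i$ with $m_i$ maximal. Substitute
$$
\xi_i=x_i\xi_i',\qquad \xi_j=\xi_j'+x_j\varphi^{m_i-m_j}\xi_i'\quad(j\ne i,\ x_j\ne0).
$$
This leaves $\Psi_j$ unchanged for $j\ne i$ and lowers the degree of $\Psi_i$, a contradiction.

\textit{Step 2: there are finite-dimensional $k$-subspaces $V,V_i\subset\kappa$, with $V$ containing any given finite set, such that}

(i) $cV_i^{p^j}\subset V$ for each non-leading term $c\varphi^j$ of $\Psi_i$;

(ii) $\Phi(x)\in V$ implies $x_i\in V_i$ for all $i$.

By Step 1, the $\kappa^q$-subspaces $c_i\kappa^{q_i}$ of $\kappa$ are independent. Choose $\kappa^q$-linear projections of $\kappa$ onto each of them which kill the others. The curve is finite over its image under Frobenius. Hence there is a divisor $H_0$ such that the projections send the Riemann--Roch space $\mathcal L(qH)$ into $\mathcal L(qH+H_0)$, for every divisor $H$. Put
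$$
V=\mathcal L(qH),\qquad V_i=\{x\mid c_ix^{q_i}\in\mathcal L(qH+H_0)\}.
$$
Then (ii) holds. For $H$ effective, the elements in (i) have poles bounded by $(q/p)H+H_1$, with $H_1$ independent of $H$. So (i) holds for $H$ large.

\textit{Step 3: lifting.} The ring $O/\pi$ has characteristic $p$ and a nil maximal ideal, so the perfect field $k$ lifts to it. Lift the residue of $u$ to $u$ and apply Hensel's lemma. This gives a section $\kappa\to M^\circ/\pi$, which induces an isomorphism
\begin{equation}\label{product}
(O/\pi)\otimes_k\kappa\cong M^\circ/\pi.
\end{equation}
For $g\in\kappa$, let $\hat g\in M^\circ$ represent its image. For a finite-dimensional $k$-subspace $V\subset\kappa$, let $E(V)$ be the $C$-span of the $\hat g$, where $g$ runs over a basis of $V$. If $0\ne e\in E(V)$, then the residue of $e/t^{\nu(e)}$ lies in $V$.

Consider elements of value greater than $-\nu(\pi)$, modulo $L^{\circ\circ}$. On these, by (\ref{additive}) and (\ref{product}), $E(V)$ does not depend on the basis and is compatible with sums, with products by the $\hat c$, and with $p$-th powers. Every such element of $M$ lies in some $E(V)$.

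\textit{Step 4.} Fix $\epsilon>0$ with $q\epsilon<\nu(\pi)$, and representatives $f_i$ of $\xi_i$ with $\nu(f_i)\ge-\epsilon$. Let $\hat\Psi_i$ be obtained by lifting the coefficients of $\Psi_i$. The relation says that
$$
\sum\hat\Psi_i(f_i)\equiv a\pmod{L^{\circ\circ}}
$$
for some $a\in M$ with $\nu(a)\ge-q\epsilon$. Choose $V$ and $V_i$ as in Step 2, with $a\in E(V)+L^{\circ\circ}$.

The space $E(V_i)$ is spherically complete, because $C$ is. So $f_i$ has a best approximation $e_i\in E(V_i)$. Put $g_i=f_i-e_i$. Then $-\epsilon\le\nu(g_i)<0$, since $\xi_i\ne0$. Let $\gamma=\min q_i\nu(g_i)$, and let $x_i$ be the residue of $g_i/t^{\gamma/q_i}$. Not all the $x_i$ are zero.

The residue of $t^{-\gamma}\sum\hat\Psi_i(g_i)$ is $\Phi(x)\ne0$. On the other hand, by (i),
$$
\sum\hat\Psi_i(g_i)\equiv a-\sum\hat\Psi_i(e_i)\in E\Bigl(V+\sum c_iV_i^{q_i}\Bigr)+L^{\circ\circ}.
$$
Hence $\Phi(x-x')\in V$ for some $x'\in\prod V_i$, and (ii) gives $x_i\in V_i$ for all $i$. If $x_i\ne0$, this lets us improve the approximation $e_i$, a contradiction.\qed
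\end{pf}

Let $M'/M$ be a finite extension with residue field $\kappa'$, and let $(b_i)$ be an orthonormal basis as in (F2). It remains orthonormal over $L$. Therefore $L'=LM'=\bigoplus Lb_i$ is immediate over $M'$, and with the obvious notation
\begin{equation}\label{basechange}
d'\Bigl(\sum f_ib_i\Bigr)=\min d(f_i),\qquad \N'=\kappa'\otimes_\kappa\N.
\end{equation}
The second identification is compatible with $\varphi$.

\begin{lem}\label{rational}
Assume that $M(T)$ is dense in $L$ and that $d(T)=0$. Then $\N$ is free on the class $[T]$. If $[f]\in\kappa^*[T]$, then $M(f)$ is dense in $L$.
\end{lem}

\begin{pf}
By (\ref{basechange}), $\nu(T-\alpha)<0$ for every $\alpha$ algebraic over $M$. Let $\partial_i$ denote the Hasse derivatives. Factoring a non-zero polynomial $g$ over $M$ into linear factors gives
\begin{equation}\label{derivative}
\nu(\partial_ig(T))>\nu(g(T))\qquad(i\ge1).
\end{equation}
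Apply this to $g-c$ for $c\in M$. Also apply Taylor's formula to $g(c)-g(T)$, with $\nu(T-c)$ tending to $0$. Together these give
\begin{equation}\label{distance}
d(g(T))=\min_{i\ge1}\nu(\partial_ig(T)).
\end{equation}
In particular $g(T)\in M^*(1+L^{\circ\circ})$, so $M[T]$ is dense in $L$.

By (\ref{distance}), sending $[g(T)]$ to the reduction of $\sum_{i\ge1}\partial_ig(T)h^i$ defines an injective linear map $\N\to\kappa[h]$. We have $\partial_j\partial_i=\binom{i+j}i\partial_{i+j}$, so (\ref{derivative}) shows that the image consists of additive polynomials. The class $\varphi^j[T]$ is sent to $h^{p^j}$. This proves the first assertion.

For the second we may assume that $f=T+e$ with $\nu(e)>0$. By (\ref{derivative}), the map $\sigma:g(T)\mapsto g(f)$ satisfies $\nu(\sigma y-y)\ge\nu(y)+\nu(e)$. It therefore extends to an $M$-linear isometry of $L$, which is inverted by a geometric series. Hence $M[f]$ is dense.\qed
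\end{pf}

\noindent\textbf{Proof of Proposition \ref{generator}.} Apply (F3) over the algebraic closure of $M$. We obtain a finite extension $M'$ and an element $T$ such that $M'(T)$ is dense in $L'$. Rescale $T$ so that $d'(T)=0$. By Lemma \ref{rational} and (\ref{basechange}), $\N$ is finitely generated. By Lemma \ref{free} it is free, necessarily of rank one.

Let $f\in L$ represent a generator; this is an open condition on $f$. Then $[f]$ generates $\N'$, so $[f]\in\kappa'^*[T]$ and $M'(f)$ is dense in $L'$. If $L_1$ is the closure of $M(f)$, then $\bigoplus L_1b_i=\bigoplus Lb_i$. Hence $L_1=L$.\qed

\section{Uniformization of real valuations}\label{rankone}

Let $\nu$ be a real valuation of $F$. Since $C$ has no proper immediate extension, $\tilde F$ has transcendence degree one or two over $k$. Suppose first that it is one. Take $u\in F^\circ$ with transcendental residue, and put $M_0=C(u)$. Let $z\in F$ be transcendental over $M_0$, and put $n=[F:M_0(z)]$. Let $Y$ be the regular projective curve over $M_0$ with function field $F$, and put $\chi=\chi(Y,\mathcal O_Y)$.

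\begin{lem}\label{genus}
Every finite subset of $F^\circ$ lies in a local ring $R\supset M_0^\circ$ which is dominated by $F^\circ$, has fraction field $F$, and satisfies one of the following conditions:

(1) $R$ is essentially smooth over $O$;

(2) the residue field of $R$ has degree at most $n-\chi$ over $\tilde M_0$.
\end{lem}

\begin{pf}
The ring $F^\circ$ is a localization of the integral closure of $M_0(z)^\circ$. So there are finitely many non-zero $g_i\in M_0[z]\cap F^\circ$ with the following property. A normal local ring with fraction field $F$, dominated by $F^\circ$ and containing the $g_i$, contains the given set.

We first find a non-constant $f\in M_0[z]\cap F^\circ$ such that the $g_i$ are integral over $M_0^\circ[f]$. It plays the role of a key polynomial. Let $\bar M$ be the algebraic closure of the completion $\hat M_0$ inside an algebraic closure of $\hat F$. The extension $\bar M(z)/\bar M$ is immediate, possibly trivial. Hence there are $\beta\in\bar M$ and $\rho\in\mathbb R$ with
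$$
\nu(z-\beta)\ge\rho>\nu(z-\alpha)\quad\text{for all roots $\alpha$ of the $g_i$.}
$$
Let $\Delta$ be the union of the discs $\nu(\cdot-\beta')\ge\rho$, where $\beta'$ runs over the conjugates of $\beta$ over $\hat M_0$. On $\Delta$, each $g_i$ has the constant value $\nu(g_i(z))$.

Let $Q$ be the minimal polynomial of $\beta$ over $\hat M_0$. The value of $Q(y)$ is a strictly increasing function of $\max_{\beta'}\nu(y-\beta')$. Thus $\Delta=\{\nu Q\ge\gamma\}$ for some $\gamma$. This remains true after a small change of the non-leading coefficients of $Q$, so we may assume $Q\in M_0[z]$. Put $f=Q/t^\gamma$. Each extension to $M_0(z)$ of the Gauss valuation of $M_0(f)$ comes from a point of $\Delta$ in some valued extension, so it is non-negative on the $g_i$. Therefore the characteristic polynomials of the $g_i$ over $M_0[f]$ have coefficients in $M_0^\circ[f]$.

Let $\mathcal Y$ be the normalization in $F$ of the projective $f$-line over $M_0^\circ$. Let $y$ be the centre of $\nu$ on $\mathcal Y$, and $R$ its local ring. Then $R$ contains the given set. By (F1), $\mathcal Y$ is proper, flat and finitely presented, and its special fibre $Z$ is reduced. So $\chi(Z,\mathcal O_Z)=\chi$. If $Z$ is regular at $y$, then (1) holds, since $k$ is perfect. Otherwise let $Z'$ be obtained from $Z$ by normalizing at $y$. Then
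$$
\chi+[k(y):\tilde M_0]\le\chi(Z',\mathcal O_{Z'})\le h^0(Z',\mathcal O_{Z'}).
$$
Every component of the reduced curve $Z'$ has a point above $f=\infty$. So $h^0(Z',\mathcal O_{Z'})$ is at most the sum of the degrees of these points. By going down, they lie in the closures of the poles of $f$ on $Y$. These closures are finite and flat over $M_0^\circ$. The poles of $f$ are those of $z$, so their degrees add up to at most $n$. This proves (2).\qed
\end{pf}

\begin{prop}\label{real}
Let $\nu$ be a real valuation of $F$. There is $u\in F\setminus C$ with the following property. Every finite subset of $F^\circ$ lies in a local ring $R$, essentially smooth over $O$, dominated by $F^\circ$, with fraction field $F$, and such that $C(u)\subset R[1/t]$.
\end{prop}

\begin{pf}
If $\tilde F/k$ has transcendence degree two, then by (F1) $F^\circ$ is the local ring at a generic point of a reduced special fibre. We take $R=F^\circ$.

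Otherwise choose $u$ as above. If $\tilde F$ is infinite over $\tilde M_0$, enlarge the given set until its residues generate an extension of degree greater than $n-\chi$, and apply Lemma \ref{genus}.

If $\tilde F$ is finite over $\tilde M_0$, choose $u$ so that this extension is separable. Then $du\ne0$. Let $M\subset\hat F$ be the unramified extension of $\hat M_0$ with residue field $\tilde F$. The extension $FM/M$ is immediate. If it is algebraic, it is trivial by (F2); if not, Proposition \ref{generator} applies. In both cases there is $f\in F$ with $du\wedge df\ne0$ and $M(f)$ dense in $\hat F$.

Then $F/C(u,f)$ is finite, separable and unramified at $\nu$. So $F^\circ$ is local-\'etale over $C(u,f)^\circ$. For the field $C(u,f)$, with $z=f$, we have $n=\chi=1$, so Lemma \ref{genus} always gives a smooth ring. The \'etale algebra, together with the given elements, descends to a large enough such ring. We take for $R$ its localization at the centre of $\nu$.\qed
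\end{pf}

\section{Uniformization of composite valuations}\label{composite}

\begin{thm}\label{local}
Let $W$ be a valuation ring of $F$ with $W\cap C=O$. There is a proper model which is toroidal at the centre of $W$.
\end{thm}

We begin with a lemma which will be used twice.

\begin{lem}\label{glue}
Let $(R,\mathfrak n)$ be a local ring with fraction field $F$, local-\'etale over a normal subring $B$, and put $\mathfrak q=\mathfrak n\cap B$. Let $S\subset R/\mathfrak n$ be local-\'etale over $B/\mathfrak q$, with fraction field $R/\mathfrak n$. Assume that the preimage $R_S\subset R$ of $S$ is dominated by a valuation ring $W$ of $F$.

For each finite set $\Sigma\subset R_S$ there is a finite set $\Theta\subset\mathfrak qB_{\mathfrak q}$ with the following property. If $B'\subset W$ is a normal ring containing $B$ and $\Theta$, then $W$ dominates a ring which is local-\'etale over $B'$, contains $\Sigma$, and has fraction field $F$.
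\end{lem}

\begin{pf}
Put $\mathfrak a=\mathfrak qB_{\mathfrak q}$. Write $S$ as a localization of $(B/\mathfrak q)[\bar z_1]$, where $g(\bar z_1)=0$ for a polynomial $g$ over $B$ such that $g'(\bar z_1)$ is a unit of $S$. Write $R$ as a localization of $E=B_{\mathfrak q}[z_1,\dots,z_l]$, with $E/\mathfrak aE=R/\mathfrak n$. We may assume that $z_1$ lifts $\bar z_1$. After subtracting polynomials in $z_1$, we may assume that $z_i\in\mathfrak aE$ for $i>1$. Then
\begin{equation}\label{equations}
g(z_1)=h_1(z),\qquad z_i=h_i(z)\quad(i>1),
\end{equation}
for polynomials $h_i$ with coefficients in $\mathfrak a$.

Write an element of $\Sigma$ as a quotient of elements of $E$, the denominator being a unit of $R$. Multiplying both by a suitable element of $E$ puts the quotient in the form
$$
\frac{g_1(z_1)+h(z)}{g_2(z_1)+h'(z)}.
$$
Here $g_1,g_2$ have coefficients in $B$, the element $g_2(\bar z_1)$ is a unit of $S$, and $h,h'$ have coefficients in $\mathfrak a$. Let $\Theta$ consist of the coefficients of all the $h_i$, $h$ and $h'$.

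The localization of $B'[z]$ at the centre of $W$ contains $\Sigma$. The Jacobian of (\ref{equations}) is a unit there, so $B'[z]$ is unramified over $B'$ at the centre. Since $B'$ is normal and $B'[z]$ is a domain containing it, it is \'etale there.\qed
\end{pf}

\noindent\textbf{Proof of Theorem \ref{local}.} The toroidal locus is open, so after refining $W$ we may assume that its residue field is $k$. Let $W_1$ be the localization of $W$ at the prime ideal $\m W$, and let $\xi$ be the centre of $W[1/t]$ on $X$. Choose an affine neighbourhood $\Spec A$ of $\xi$ on which $\Omega^2$ has a generator $\omega$ and $D=\{d_1\cdots d_e=0\}$, where the $d_i$ are part of a regular system of parameters at $\xi$.

\textit{Step 1. There is a local ring $R$, essentially smooth over $O$, dominated by $W_1$, with fraction field $F$, such that:}

(a) $A\subset R[1/t]$, and $\omega$ generates $\Omega^2_{R[1/t]/C}$;

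(b) constant multiples of the $d_i$ lie in $R$ and reduce to part of a regular system of parameters of $R/\m R$.

If $\xi$ is the generic point, then $W_1$ is the ring of a real valuation and $e=0$. Shrink $\Spec A$ so that $A$ contains the element $u$ of Proposition \ref{real}. Apply that proposition to constant multiples of generators of $A$. Then $R[1/t]$ is an overring of the Dedekind domain $A\otimes_{C[u]}C(u)$. So its local rings are local rings of $A$, and (a) holds.

Otherwise let $y$ be a regular system of parameters of $\mathcal O_{X,\xi}$ containing the $d_i$, and let $S$ be the real valuation ring of $C(\xi)$ induced by $W_1$. If $\xi$ is closed, then $S=O$, and we put $B=O[y]$. If $\xi$ is the generic point of a curve, the residue field of $S$ is transcendental over $k$. By (F1), $S$ is then local-\'etale over some $O[u]$. We lift $u$ to $\mathcal O_{X,\xi}$ and put $B=O[u,y]$.

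In both cases $\mathcal O_{X,\xi}$ is local-\'etale over $B$, and $\mathfrak q=(y)$. Let $j$ be the ratio of $\omega$ to the coordinate $2$-form of $B$. Apply Lemma \ref{glue} to $W_1$, with $\Sigma$ consisting of constant multiples of $j^{\pm1}$ and of generators of $A$. Let $B'$ be the localization of $B[y/t^\gamma]$ at the centre. A given element of $B\setminus\mathfrak q$ is a constant times a unit of $B'$ when $\gamma$ is large, the constant being independent of $\gamma$. So $\Theta\subset B'$ for large $\gamma$, and the lemma gives $R$.

\textit{Step 2.} The residue field of $R$ is a function field over $k$, of dimension $r\le2$. If $r=0$, then $R$ is already the local ring of a toroidal point and is dominated by $W$. Suppose that $r>0$.

By resolution for curves and surfaces over $k$, the valuation ring induced by $W$ dominates the local ring $S$ of a smooth closed point on a model of this residue field. Let $a_1,\dots,a_r\in R$ lift regular parameters of $S$. If $r=1$, let $y\in R$ lift a regular parameter of $R/\m R$, chosen as in (b) if $e=1$. Then $R$ is local-\'etale over $B=O[a_1,y]$ or $B=O[a_1,a_2]$.

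Apply Lemma \ref{glue} to $W$. As before, $\Sigma$ consists of small constant multiples of generators of $A$ and of $j^{\pm1}$, where $j$ is now computed in the new coordinates. Let $b\in B\setminus\mathfrak q$ be a common denominator of $\Theta$.

We enlarge $B$ to a polynomial ring $B_1\subset W$. If $r=1$, replace $y$ by $y/t^\gamma$, with $\gamma>0$ small. If $r=2$, lift quadratic transforms of $k[a_1,a_2]$ along $W$, until the total transform of the reduction of $b$ and the exceptional curves have normal crossings at the centre. In both cases $\Theta\subset b^{-1}\m B_1$.

Let $b'$ be the Jacobian of $B_1$ over $B$, divided by its content. We can choose \'etale coordinates $x_1,x_2\in B_1$ vanishing at the centre such that, modulo $\m$, both $b$ and $b'$ are monomials in $x_1,\dots,x_r$ times units. For $r=1$ we take $x_1=a_1$ and $x_2=y/t^\gamma$.

The elements $x_1,\dots,x_r$ are units of $W_1$. Hence $x_0=t^\epsilon/(x_1\cdots x_r)$ lies in $\m W$ for every $\epsilon>0$. Let $B'$ be the localization of $B_1[x_0]$ at the centre of $W$. It is local-\'etale over
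$$
O[x_0,x_1,x_2]/(x_0\cdots x_r-t^\epsilon).
$$
For small $\epsilon$, each of the finitely many elements of $\m$ involved above is divisible in $B'$ by a high power of $x_1\cdots x_r$. Then $b$ and $b'$ are monomials times units in $B'$, and $\Theta\subset B'$. Lemma \ref{glue} now gives a ring local-\'etale over $B'$ which satisfies (a).

\textit{Step 3.} Spread this ring out to an affine $O$-scheme. After shrinking, its generic fibre is \'etale and birational over $\Spec A$, by (a). So it is open in $X$. By the choice of coordinates, the scheme is toroidal. Glue it to $X$, take a Nagata compactification and normalize.\qed

\section{Newton polygons along an edge}\label{newton}

Let $E\supset C$ be a real valued field whose completion is defectless. Consider polynomials $f_0,\dots,f_l\in E[z]$. Assume that $f_0$ is monic of degree $m\ge1$, that the others have smaller degree, and that one of them is a non-zero element of $E$. For $g\in E$ write
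$$
f_j=\sum_ia_{ji}(g)(z-g)^{m-i},\qquad\rho(g)=\min_{j,\ i\ge1}\frac{\nu(a_{ji}(g))}i.
$$
Thus $\rho(g)$ is the first slope of the Newton polygon of the system. It is bounded above independently of $g$. Let $\init_gf_j\in\tilde E[\bar z]$ be the reduction of $t^{-m\rho(g)}f_j(g+t^{\rho(g)}\bar z)$.

\begin{defn}
The element $g$ is \textbf{prepared} unless $\init_gf_0=(\bar z-\theta)^m$ for some $\theta\in\tilde E$ and $\init_gf_j=0$ for all $j>0$.
\end{defn}

The disc $\nu(z-g)\ge\rho(g)$ contains the roots of $f_0$. We have $\rho(g')\ge\rho(g)$ if and only if $g'$ lies in this disc. The inequality is strict if and only if $g$ is not prepared and $(g'-g)/t^{\rho(g)}$ has residue $\theta$. So $g$ is prepared exactly when $\rho(g)$ is maximal.

\begin{lem}\label{prepared}
A prepared element exists.
\end{lem}

\begin{pf}
Let $\alpha$ be a root of $f_0$. Since $\hat E(\alpha)$ has an orthonormal basis containing $1$, the root $\alpha$ has a best approximation in $\hat E$. This approximation lies in all the above discs. As $\rho$ is bounded, so does every nearby element of $E$.\qed
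\end{pf}

By (F2), this applies to the valued fields in the next two lemmas.

\begin{lem}\label{smoothprep}
Let $R=O\{x\}$, with the Gauss valuation, and assume that $f_j\in R[z]$ for all $j$. Then some $g\in R$ is prepared.
\end{lem}

\begin{pf}
Let $h/a$ be prepared, with $h,a\in R$ and $\nu(a)=0$. By (F4), $R/aR$ is a finite free $O$-module. The divisibility of the class of $h$ in this module shows that $h/a$ has a best approximation $g\in R$. Suppose that $g$ is not prepared. Then $\theta$ is integral over the normal ring $R/\m R$, so it lifts to some $\hat\theta\in R$. But $g+t^{\rho(g)}\hat\theta$ is then a better approximation.\qed
\end{pf}

For a segment or ray $\Lambda$, let $R_\Lambda$ be the henselization at its closed orbit of the one-variable toric ring $O[\Lambda]\subset C[x^{\pm1}]$. Each $s\in\Lambda$ gives a valuation $\nu_s$ of $R_\Lambda$, and hence a function $\rho_s$.

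\begin{lem}\label{edgeprep}
Assume that $f_j\in R_\Lambda[1/t][z]$ for all $j$, and that one of them is a unit of $R_\Lambda[1/t]$. Then $\Lambda$ has a finite subdivision such that for each piece $\Lambda'$ there is $g\in R_{\Lambda'}[1/t]$ with the following properties:

(1) $g$ is prepared for every $\nu_s$ with $s\in\Lambda'$;

(2) $\rho_s(g)$ is an affine function of $s\in\Lambda'$ with rational slope, and is constant if $\Lambda'$ is a ray.
\end{lem}

\begin{pf}
By compactness, it suffices to find $g$ on a short interval on each side of each $s\in\Lambda$, and near infinity if $\Lambda$ is a ray.

Fix $s$ and a side, and take $g$ prepared for $\nu_s$. The side defines a discrete valuation $\mathrm{ord}$ of the residue field $\kappa_s$ of $\nu_s$, which is $k(\bar x)$ or its henselization. For $\theta\in\kappa_s$, let $\bar\rho(\theta)\in\frac1{m!}\mathbb Z$ be the first slope at $\theta$ of the system $(\init_gf_j)$ with respect to $\mathrm{ord}$.

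The function $\bar\rho$ is bounded above. Otherwise $\init_gf_j=0$ for $j>0$, and $\init_gf_0$ has an $m$-fold root in the completion of $\kappa_s$. This root is purely inseparable over $\kappa_s$, whereas the completion is separable. So the root lies in $\kappa_s$, which is impossible as $g$ is prepared. After moving $g$ within its disc, we may therefore assume that $\bar\rho$ is maximal at $0$.

For a fixed function $h\ne0$, let $\bar h$ be the residue of $h/t^{\nu_s(h)}$. For $s'$ near $s$ on the given side,
$$
\nu_{s'}(h)=\nu_s(h)+|s'-s|\,\mathrm{ord}(\bar h),
$$
and $h$ is a monomial times a unit on a short interval. Apply this to $g$ and to the $a_{ji}(g)$. We get $\rho_{s'}(g)=\rho_s(g)+|s'-s|\bar\rho(0)$, and the initial forms at $s'$ are the quasi-homogeneous parts of lowest order of those at $s$. If $g$ were not prepared at $s'$, the $m$-fold root would be a monomial in $\bar x$. Translating by it would increase $\bar\rho$, a contradiction.

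Finally, let $\Lambda$ be a ray, and let $g\in C$ be a root of $f_0|_{x=0}$. For large $s$, both $\rho_s(g)$ and the initial forms are those of the system restricted to $x=0$. There $\bar z$ divides $\init_gf_0$, while the initial forms are not all multiples of $\bar z^m$. So $g$ is prepared.\qed
\end{pf}

\section{Principalization of vertical ideals}\label{principal}

\begin{thm}\label{princ}
Let $U$ be a toroidal model, not necessarily proper, and $I$ a vertical ideal on $U$. There is a modification $U'\to U$ such that $U'$ is toroidal, $I\mathcal O_{U'}$ is invertible, and the following holds.

$(*)$ Let $\eta$ be a component of $U'_s$ whose centre on $U$ is not a closed point. Then either $\eta$ is in the skeleton of $U$, or $\eta$ lies on a path of real valuations, all with the same centre on $U$, along which the value of $I$ is strictly increasing.
\end{thm}

Call a vertical ideal on an almost toroidal model \textbf{clean} if near each closed point it has the form $\mu J$, where $\mu$ is a monomial invertible on the generic fibre and $J$ does not vanish identically on the stratum of the point. At an edge point of index $b>1$ this is read on the cover (\ref{cover}), where the stratum is the $w$-axis. The \textbf{order} at the point is the order of the restriction of $J$ to the stratum. It is zero on the zero-dimensional strata.

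The order is upper semicontinuous. This is clear on each stratum, and it follows from (F4) near an edge point. Toroidal modifications preserve cleanness and the maximal order.

\noindent\textbf{Proof of Theorem \ref{princ}.} By (T1) we may assume that $I$ is clean. Let $m$ be the maximal order, and suppose that $m>0$. We shall lower $m$, staying among almost toroidal models and clean ideals.

The points of order $m$ form a closed set which meets each one-dimensional stratum in finitely many points. If it contains a curve $Z$ of a two-dimensional stratum, then $Z$ is smooth by the maximality of $m$, and $J$ restricts near $Z$ to the $m$-th power of the ideal of $Z$. Let $\Sigma$ be the set of points of order $m$ other than the isolated interior points.

\noindent\textbf{Step 1. Removing $\Sigma$.}

\textit{Coordinates.} Let $y\in\Sigma$ be an edge point, with half-strip $\{s\in\Lambda,\ r\ge\lambda(s)\}$. By (F4), $J$ is generated by a distinguished polynomial of degree $m$ in $w$ and by polynomials of smaller degree. Since $I$ is generated by invariants, these can all be taken of the same $\mu_b$-weight as $w^m$. Dividing by $u^{am}$ gives a system $f_j\in R_\Lambda[1/t][z]$ as in Lemma \ref{edgeprep}; the unit comes from a constant in $I$. As $J$ restricts to $(w^m)$ on the axis, we have $\rho_s(0)>\lambda(s)$ in the interior of $\Lambda$.

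By (T2), one toroidal modification refines the subdivisions of Lemma \ref{edgeprep} for all these points $y$. We replace the model by this modification and redefine $\Sigma$ on it. Its edge points of order $m$ are the closed orbits of the smaller half-strips. On each of them the prepared element satisfies $\nu_s(g)\ge\rho_s(0)$, so replacing $z$ by $z-g$ is a change of the coordinate $w$. Thus we may assume that $0$ is prepared for all $s\in\Lambda$, and that $\rho=\rho_s(0)$ is affine.

At an interior point of $\Sigma$, choose coordinates $(x,w)$ such that $w$ reduces to an equation of the curve. Put $z=w$ and $\lambda=0$. By (F4) and Lemma \ref{smoothprep}, we may again assume that $0$ is prepared, with $\rho>0$.

\textit{The modification.} In each chart we cut the region $r\ge\lambda$ along $r=\rho$. Let $N$ be sufficiently divisible, and let $\tau$ be a monomial of value $mN(\rho-\lambda)$. Since $\nu(a_{ji})\ge i\rho$ and $f_0$ is monic, the ideals
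\begin{equation}\label{centre}
J^N+(\tau)\qquad\text{and}\qquad(w^{mN},\tau)
\end{equation}
have the same integral closure. So the cut is the modification along $J^N+(\tau)$.

On a component of the special fibre through the point, $\rho-\lambda$ is positive exactly when a curve $Z\subset\Sigma$ of that component passes through the point. This is because $0$ is prepared there. Denote this value by $r(Z)$. The ideals $J^N+(\tau)$ are supported on $\Sigma$, and $\tau$ is determined up to a unit by the numbers $r(Z)$. So these ideals glue, provided that $r(Z)$ does not depend on the chart.

Suppose that two charts give values $r<r'$. Over the generic point of $Z$, consider the modification along $J+(t^{mr})$. In both charts it is the blowing up of $(w,t^r)$. On the new component, $t^{-mr}J$ restricts to $(\init_0f_j)_j$ in the first chart and to $(\bar z^m)$ in the second. The second ideal has order $m$ along a curve dominating $Z$. The first does not, since $0$ is prepared. This contradiction shows that the ideals glue. We perform the resulting modification.

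\textit{The effect.} Each half-strip is cut into the polyhedron $\lambda\le r\le\rho$ and the half-strip $r\ge\rho$. So the new model is almost toroidal. On the new strata with $r<\rho$, the quotient $f_0/z^m$ is a unit and the $f_j/z^m$ are regular, so the order is zero. On the strata with $r=\rho$, the new ideal $J$ restricts to the ideal generated by the initial forms. In particular $I$ is still clean.

On a new component, this ideal contains a monic polynomial of degree $m$ in the fibre coordinate $\bar z$. So the order is at most $m$. It equals $m$ at only finitely many points, because $0$ is prepared.

On a new one-dimensional stratum with $r=\rho$, the initial forms are quasi-homogeneous in $(\bar x,\bar z)$. At the closed orbit, the order is the least exponent of $\bar z$ occurring in them, which is less than $m$. At the other points, the forms become polynomials in the coordinate of the stratum. Their degree is at most $m/b'$, where $b'$ is the denominator of the slope of $\rho$. Order $m$ would require $b'=1$ and a common $m$-fold root, which is excluded since $0$ is prepared.

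Hence all the remaining points of order $m$ are isolated interior points.

\noindent\textbf{Step 2. Removing the isolated interior points.}

Let $y$ be such a point, and $\bar J$ the restriction of $J$ to the special fibre. Let $\delta=\delta(y)\ge1$ be the largest number such that, for some regular parameters $(\bar x,\bar w)$,
$$
\bar J\subset(\bar x^i\bar w^j\mid i+\delta j\ge m\delta).
$$
This is Hironaka's invariant \cite{Hi}. It belongs to $\frac1{m!}\mathbb Z$. It is finite, for otherwise $\bar J$ would be formally $(\bar w^m)$ and $y$ would not be isolated.

Lift the parameters to $(x,w)$, with weights $(1,\delta)$, and expand generators of $J$ as $f=\sum c_{ij}x^iw^j$. Let $r$ be the largest real number such that
$$
\nu(c_{ij})\ge r(m\delta-i-\delta j)
$$
for all these coefficients. Then $r>0$, and $r$ is bounded independently of the lifts because $J$ is vertical. A substitution
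\begin{equation}\label{substitution}
x\mapsto x-c,\quad w\mapsto w-\sum_{i<\delta}c_ix^i,\qquad\nu(c)\ge r,\quad\nu(c_i)\ge(\delta-i)r,
\end{equation}
does not decrease $r$.

We may assume that no such substitution increases $r$. Indeed, a well ordered sequence of substitutions increasing $r$ determines nested balls for the total translation of $x$. After expanding around a point of their intersection, it determines nested balls for each coefficient of the translation of $w$. Since $C$ is spherically complete, we can pass to the limit, and the process must stop.

Perform the modification along $(x^{N\delta},w^N,t^{Nr\delta})$, with $N\delta$ an integer. It is supported at $y$. It cuts the quadrant into two half-strips and a translated quadrant, so the result is almost toroidal. The new two-dimensional stratum is an affine plane, with coordinates $x_1$ and $w_1$ given by the residues of $x/t^r$ and $w/t^{r\delta}$. On it, the new ideal $J$ is generated by the reductions $f_1$ of the $t^{-rm\delta}f$. They are polynomials of weighted degree at most $m\delta$. Their parts of degree $m\delta$ are the weighted initial forms of the generators of $\bar J$.

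These parts generate $J$ on the new one-dimensional stratum, a weighted projective line. If $\delta>1$, one of them contains $w_1^m$, so the order is zero at the point $x_1=0$ of this line. By the maximality of $\delta$, they are not all multiples of the $m$-th power of one coordinate of weight $\delta$. As in Step 1, the order is therefore less than $m$ along the whole line.

On the plane the order is at most $m$. Let $y'$ be a point of order $m$. We claim that $\delta(y')<\delta$; in particular, $y'$ is isolated. Suppose not, and translate $y'$ to the origin. If $\delta=1$, all the $f_1$ are then homogeneous of degree $m$. If $\delta>1$, some $f_1$ contains $w_1^m$, so the second parameter in the definition of $\delta(y')$ is transversal to $x_1=0$. It matters only up to a unit and modulo terms of order at least $\delta$. Hence it can be taken of the form $w_1-\sum_{i<\delta}\bar c_ix_1^i$. In the new coordinates, the $f_1$ have weighted order at least $m\delta$ and weighted degree at most $m\delta$, so they are again homogeneous. In both cases, lifting the change of coordinates gives a substitution (\ref{substitution}) which increases $r$. This proves the claim.

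Since $\delta\in\frac1{m!}\mathbb Z$, finitely many repetitions of Step 2 remove all points of order $m$.

\noindent\textbf{Step 3. End of the proof.}

By induction we reach $m=0$. Then $I$ is generated on each cover by one of its own generators, so it is invertible.

It remains to remove the edge points of index $b>1$. Round the slope of $\lambda$ up and down to integers. Through the left vertex of the half-strip draw the line with the larger slope, and through the right vertex the line with the smaller slope. Join their intersection point to the two vertices, and draw the vertical ray above it. This cuts the half-strip into a triangle and two half-strips of index one. It is a star subdivision, given by a monomial ideal supported at the closed orbit. After these modifications the model is toroidal.

Finally we check $(*)$. Toroidal modifications do not change the skeleton. The modifications of Steps 2 and 3 take place over closed points. The valuations with non-closed centre which Step 1 adds to the skeleton are the monomial valuations $\eta_r$ with $\eta_r(w)=r$, for $0<r\le r(Z)$. They are all centred at the generic point of $Z$, and $\eta_r(I)=\mathrm{const}+mr$.\qed

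\section{Proof of the main theorems}\label{proof}

\begin{prop}\label{patch}
Let $\X_1$ and $\X_2$ be proper models. There is a proper model $\X$ such that every valuation whose centre is toroidal on $\X_1$ or on $\X_2$ has toroidal centre on $\X$.
\end{prop}

\begin{pf}
Take a common modification of $\X_1$ and $\X_2$, given by an ideal on $\X_2$. Principalize this ideal on the toroidal locus of $\X_2$ by Theorem \ref{princ}. Extend the ideal defining the principalization to $\X_2$, and modify along the product of the two ideals. In this way we may assume that $\X_2\to\X_1$ is the modification along a vertical ideal $I$.

Let $U$ be the toroidal locus of $\X_1$, and $U_2$ its preimage in $\X_2$. Apply Theorem \ref{princ} to $U$ and $I$. We obtain a modification $U'\to U$ along an ideal $\mathfrak b_0$, and it factors through $U_2$.

\noindent\textbf{Claim.} \textit{Let $\eta$ be a component of $U'_s$ whose centre $\zeta$ on $U$ is not closed and whose centre on $\X_2$ is toroidal. Then $\eta$ is in the skeleton of the toroidal locus of $\X_2$.}

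Suppose not. Then the centres of $\eta$ on $\X_2$ and on $U$ are generic points of curves. After a toroidal modification as in (T2), the centre of $\eta$ on $\X_2$ becomes the generic point $\zeta'$ of a curve inside a two-dimensional stratum.

Let $\mathcal B$ be the set of real valuations centred at $\zeta'$. Having centre in the closure of $\zeta'$ is an open condition, and the other points of this closure are closed. Hence $\mathcal B$ is a neighbourhood of $\eta$ among the real valuations centred at $\zeta$.

Near $\zeta'$ the model is smooth over $O$ and does not meet the closure of $D$. So a function invertible on $X\setminus D$ near $\zeta'$ is a constant times a unit. Therefore $I$ and all vertical monomial ideals of $U$ have constant values on $\mathcal B$. For $I$, this excludes the second alternative in $(*)$. For the monomial ideals, it excludes by (T2) that $\eta$ lies inside an edge of the skeleton of $U$, which is the first alternative. The claim is proved.

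Let $\mathfrak b$ be the quasi-coherent ideal on $\X_2$ defined by the conditions $\eta(g)\ge\eta(\mathfrak b_0)$, where $\eta$ runs over the components of $U'_s$. On $U_2$ it lies between $\mathfrak b_0\mathcal O_{U_2}$ and its integral closure.

Let $y$ be a toroidal point of $\X_2\setminus U_2$. Near $y$, only those $\eta$ matter whose centre specializes to $y$. Their centres on $\X_2$ are toroidal, and their centres on $U$ specialize to a point outside $U$. So the claim applies to them, and $\mathfrak b$ is monomial near $y$.

Choose a vertical ideal contained in $\mathfrak b$ which contains $\mathfrak b_0\mathcal O_{U_2}$ on $U_2$ and equals $\mathfrak b$ near all these points $y$. Let $\X$ be the modification of $\X_2$ along it. Over $U_2$ it is $U'$, and over the points $y$ it is a toroidal modification.\qed
\end{pf}

\noindent\textbf{Proof of Theorem \ref{main2}.} First let $K=C$. The valuation rings $W$ of $F$ with $W\cap C=O$ form a quasi-compact space. For each proper model, those with toroidal centre form an open subset. By Theorem \ref{local}, finitely many of these subsets cover the space. By Proposition \ref{patch}, there is a proper model $\X_1$ which is toroidal everywhere.

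Take a common modification of $\X_1$, of the normalization of $\X_0$, and of some projective model. Apply Theorem \ref{princ} to the ideal on $\X_1$ which defines it. The result is toroidal and projective, and it dominates $\X_0$.

In general, embed $K$ as a valued field in a field $C$ as above, and let $\X$ be the model just obtained over $O$. Consider the following data: the projective scheme $\X$; its morphism to $\X_0$, which is an isomorphism on generic fibres over $C$; a finite \'etale covering family; and the \'etale maps to the schemes $\Spec O[P]$, compatible with $D$. Each $O[P]$ is generated by finitely many monomials $c_ix^{n_i}$, subject to finitely many binomial relations. All these data are defined over a finitely generated $K^\circ$-subalgebra $B\subset O$, which we take to contain $c_i$ or $c_i^{-1}$ for each $i$.

Algebraically closed non-trivially valued fields are model complete \cite{Ro}. So there is a $K^\circ$-homomorphism $B\to K^\circ$ which kills none of these constants. Base change gives a projective $K^\circ$-scheme over $\X_0$ with generic fibre $X$. Remove its torsion and normalize it. By (F1) the result is still projective. Both operations commute with \'etale maps, and they turn each specialized binomial algebra into a toric algebra $K^\circ[P']$. So the resulting model is toroidal.\qed

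\noindent\textbf{Proof of Theorem \ref{main1}.} Extend the valuation to an algebraic closure of $K$ and apply Theorem \ref{main2}. The model and its charts descend to the valuation ring of a finite extension $K'$. We choose $K'$ so that its value group contains the coordinates of all the vertices, and so that the components of $D$ are defined over it. We obtain a projective log smooth model over a discrete valuation ring.

We conclude with the combinatorial part of the semistable reduction theorem, which holds in every characteristic (\cite[Chapters III and IV]{KKMS}; see \cite[\S1]{Sa} for log smooth schemes). It states that, after a further finite extension, such a model has a projective toroidal modification which is regular, has reduced special fibre, and has simple normal crossings boundary. The cones belonging to $(X,D)$ are already regular and are not subdivided. So the generic fibre is unchanged, and this is the required model.\qed

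\end{document}
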